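# Every tropical curve lifts after scaling its weights, in positive residue characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over any algebraically closed valued field of positive residue characteristic, such as $\mathbb C_p$, every tropical curve in $\mathbb R^n$ becomes the tropicalization of an algebraic curve once its weights are multiplied by a suitable integer. For a connected tropical curve other than a line, the lift can be taken irreducible and of the same genus. This stronger statement fails in residue characteristic zero. In positive residue characteristic we also solve, up to scaling, the lifting problem of Bogart and Katz for a curve in a hypersurface, and we prove a local-to-global theorem for curves on a fixed unimodular surface.

## 1. Introduction

Let $K$ be an algebraically closed field with a nontrivial valuation $\operatorname{val}\colon K^*\to\mathbb R$. Write $\Lambda$ for the value group, $R$ for the valuation ring, $\mathfrak m$ for its maximal ideal and $\kappa$ for the residue field. Put $T=\mathbb G_{m,K}^n$.

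A *tropical curve* is a finite, purely one-dimensional polyhedral complex $\Gamma\subset\mathbb R^n$ with vertices in $\Lambda^n$, rational edge directions, and positive integer weights satisfying the balancing condition. We write $N\Gamma$ for the same complex with all weights multiplied by $N$.

The tropicalization of an irreducible curve in $T$ is a connected tropical curve [MS]. The *lifting problem* asks which tropical curves arise in this way. Bogart and Katz [BK] open with this question: how special must a tropicalization be?

### Previous results

Plane tropical curves lift [MS], and so do trees [NS, Sp]. There are lifting theorems for non-superabundant curves, going back to Mikhalkin (see [CFPU]), and for certain chains of cycles [JR]. In genus one, Speyer found the well-spacedness obstruction [Sp], and the theory was completed in residue characteristic zero in [RSW, CK]. Higher genus brings further obstructions [Ka, Ko], and Cela and Koyama describe the general problem as "almost completely open" [CK].

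For an arbitrary $\Gamma$, the known positive results change either the target or the graph. Ranganathan replaces the toric variety by its Artin fan [Ra]. Baker and Rabinoff lift piecewise linear functions on a skeleton, but the lifts can have extra zeros and poles, which add rays to the tropicalization [BR].

For curves in surfaces, local obstructions were found in [BK, BS, GSW]. There are algorithms for curves in a plane [GSW, BG].

### Results

**Theorem A.** *Suppose that $\operatorname{char}\kappa=p>0$. Let $\Gamma\subset\mathbb R^n$ be a connected tropical curve that is not a straight line. There is an integer $N_0\ge1$ such that, for every positive multiple $N$ of $N_0$, there is an irreducible curve $C\subset T$ of geometric genus $b_1(\Gamma)$ with*
$$\operatorname{Trop}(C)=N\Gamma .$$

There is no condition on $n$, the genus, the valences or the edge lengths. The field may have characteristic zero and need not be complete. For example, it may be $\overline{\mathbb Q}$ with a $p$-adic valuation. Since a straight line lifts to a translate of a subtorus, we obtain a converse to the structure theorem for curves.

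**Corollary.** *If $\operatorname{char}\kappa>0$, a subset of $\mathbb R^n$ is the tropicalization of an irreducible curve if and only if it is the support of a connected tropical curve.*

There is no analogue in dimension two. The balanced fan of Babaee and Huh [BH] violates the Hodge index theorem, and so do its multiples.

The hypothesis on $\kappa$ in Theorem A is necessary. Normalize the valuation so that $1\in\Lambda$.

**Theorem B.** *There is a connected trivalent tropical curve $\Gamma_0\subset\mathbb R^3$ with $b_1(\Gamma_0)=3$ and the following property. If $N\Gamma_0$ is the tropicalization of an irreducible curve of geometric genus at most $3$, then $2N=0$ in $\kappa$.*

Thus the conclusion of Theorem A holds for all $\Gamma$ if and only if $\operatorname{char}\kappa>0$. We do not decide whether, in residue characteristic zero, some multiple always lifts to a curve of larger genus.

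The *lifting problem for pairs* [BK] asks whether a tropical curve and a tropical hypersurface containing it can be lifted together. Tropical hypersurfaces are assumed to be defined over $\Lambda$.

**Theorem C.** *Suppose that $\operatorname{char}\kappa>0$. Let $\Gamma$ be a tropical curve contained in a tropical hypersurface $\Sigma\subset\mathbb R^n$. There are a curve $C$, a hypersurface $V\supset C$ and positive integers $N,N'$ with $\operatorname{Trop}(C)=N\Gamma$ and $\operatorname{Trop}(V)=N'\Sigma$. If $n\ge3$ and the Newton polytope of $\Sigma$ has dimension $n$, then $V$ can be taken integral.*

In the *relative lifting problem* the surface is fixed. Let $V\subset\mathbb G_m^3$ be a *unimodular surface of degree $d$*. This means that its Newton polytope is $d$ times the standard simplex and its Newton subdivision is unimodular. Let $\Gamma\subset\operatorname{Trop}(V)$, and let $w\in\Gamma$ be a vertex of $\operatorname{Trop}(V)$. We say that $\Gamma$ *lifts positively at $w$* if

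- some multiple of $\operatorname{Star}_w\Gamma$ is the tropicalization of an irreducible curve in the plane $\operatorname{in}_wV$, and
- the local self-intersection number of $\Gamma$ at $w$ is positive.

The latter number is combinatorial [BS]. In the notation of §6 it is $L_w^2$.

**Theorem D.** *Let $K$ be the algebraic closure of a non-archimedean local field, and let $V$ be a unimodular surface of degree $d$. Let $\Gamma\subset\operatorname{Trop}(V)$ be a tropical curve whose rays have directions among $e_1,e_2,e_3,-e_1-e_2-e_3$. Assume one of the following:*

*(a) $d\le3$;*

*(b) a multiple of $\Gamma$ is the divisor of a rational piecewise linear function $\varphi$ on $\operatorname{Trop}(V)$ such that $\varphi-k\min(0,w_1,w_2,w_3)$ is bounded for some $k>0$.*

*If $\Gamma$ lifts positively at every vertex of $\operatorname{Trop}(V)$ that it contains, then a multiple of $\Gamma$ is the tropicalization of an effective divisor on $V$. In particular, this holds if $\Gamma$ contains no vertex of $\operatorname{Trop}(V)$.*

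### Method

To lift $N\Gamma$, we take a curve whose skeleton is $\Gamma$ with its edges shortened by the factor $N$. The obstruction to finding the coordinate functions is the $N$-th power of a line bundle of multidegree zero. Moving the points at infinity within their residue discs does not change the tropicalization. We show that such moves absorb any obstruction that is trivial to order greater than $B/N$, where $B$ depends only on $\Gamma$. Frobenius then makes the obstruction trivial to that order.

The use of torsion in Picard groups over $\overline{\mathbb F}_p$ and its thickenings goes back to Artin [Ar], and is central to [MB, Ke]. The slope estimate in Lemma 1 follows an idea from [KRZ]. Theorem B adapts Katz's weak well-spacedness obstruction [Ka].

We use the standard theory of skeleta [BPR], over the completion of $K$. The tropicalization of a map from a smooth curve to $T$ factors through a balanced piecewise linear map on a skeleton. If the map is birational onto its image, the weight of a segment in the image is the sum of the lattice lengths of the slope vectors of the edges above it.

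## 2. Two lemmas on nodal curves

Let $\mathcal X$ be a projective nodal curve over $R$ with smooth connected generic fibre of genus $g$. Assume that the components of the special fibre are smooth and rational. Metrize the dual graph by giving a node $\xi\eta=\pi$ the length $\operatorname{val}\pi$. Put
$$B(\mathcal X)=2\cdot(\text{number of edges})\cdot(\text{total length}).$$

**Lemma 1.** *Let $\sigma$ be a section through the smooth locus, and let $N>2g$. Every $\delta\in R$ with $\operatorname{val}\delta\ge B(\mathcal X)$ annihilates $H^1(\mathcal X,\mathcal O(N\sigma))$.*

*Proof.* The module in question is the cokernel of the connecting map
$$H^0(\mathcal O(N\sigma)|_{N\sigma})\longrightarrow H^1(\mathcal X,\mathcal O).$$
By duality, this map is the transpose of the restriction
$$\rho\colon H^0(\mathcal X,\omega_{\mathcal X/R})\longrightarrow H^0(\omega_{\mathcal X/R}|_{N\sigma}),$$
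a map between free modules of ranks $g$ and $N$. By Smith normal form, it suffices to prove the following: if a form $\omega$ is nonzero modulo $\mathfrak m$, then some coordinate of $\rho(\omega)$ has valuation at most $B(\mathcal X)$.

Let $F\ge0$ be the valuation of $\omega$ along the skeleton, measured against local generators of $\omega_{\mathcal X/R}$. It is continuous and piecewise linear. It vanishes at some vertex, because the special fibre is reduced.

At each point $y$ of the graph, the outgoing slopes of $F$ sum to at most $\operatorname{valence}(y)-2$. Indeed, the rescaled reduction of $\omega$ at $y$ is a nonzero rational section of the log canonical bundle of a rational curve, and this bundle has degree $\operatorname{valence}(y)-2$. The orders of the section at the special points are the outgoing slopes, and it has no other poles.

Sum these inequalities over the vertices and break points in $\{F<c\}$, for general $c$. The interior slopes cancel. What remains is the sum of the absolute values of the slopes at the points of $F^{-1}(c)$. So every slope is at most twice the number of edges in absolute value, and hence $F\le B(\mathcal X)$.

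Let $a$ be the component meeting $\sigma$, and choose $\gamma\in R$ with $\operatorname{val}\gamma=F(a)$. Then $\omega/\gamma$ is regular near $\sigma$ and has nonzero reduction there. The order of this reduction at $\sigma$ is the number of zeros of $\omega$ in the residue disc of $\sigma$, which is at most $2g-2<N$. Thus $\rho(\omega)/\gamma$ is nonzero modulo $\mathfrak m$. ∎

**Lemma 2.** *Let $L$ be a line bundle on $\mathcal X$, and let $\delta\neq0$ annihilate $H^1(\mathcal X,L)$. Let $P$ be a line bundle that is trivial modulo $b$, where $0\ne b\in\delta\mathfrak m$. For every section $s$ of $L$ there is a section of $L\otimes P$ that agrees with $s$ on the special fibre, under the given trivialization.*

*Proof.* Put $L'=L\otimes P$, $H=H^1(\mathcal X,L')$ and $c=b/\delta\in\mathfrak m$. Top cohomology is finitely generated and commutes with base change, so
$$H/bH\cong H^1(\mathcal X,L)/bH^1(\mathcal X,L).$$
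Hence $\delta H\subset bH=c\,\delta H$, and Nakayama's lemma gives $\delta H=0$.

The section $s$ gives a section of $L'/bL'$. Let $o\in H$ be its image under the connecting map for $0\to L'\xrightarrow{b}L'\to L'/bL'\to0$. This sequence maps to the corresponding sequence for $c$, by multiplication by $\delta$ on the left and the identity in the middle. So the obstruction to lifting $s\bmod c$ to a section of $L'$ is $\delta o=0$. ∎

## 3. Proof of Theorem A

### Step 1. Combinatorial data

After translating $\Gamma$ and passing to a subtorus, we may assume that $\Gamma$ affinely spans $\mathbb R^n$. Then $n\ge2$.

Let $G$ be the graph of vertices and bounded edges of $\Gamma$, and put $g=b_1(G)$. Write $h_v\in\Lambda^n$ for the position of a vertex $v$. For an edge $e$ oriented from $v$ to $w$, let $u_e\in\mathbb Z^n$ be its weight times its primitive direction. Define $\ell_e>0$ by
$$h_w-h_v=\ell_eu_e .$$
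Replace each ray by as many *legs* as its weight. Leg $j$ starts at a vertex $a_j$ and has primitive direction $u_j$. Balancing says that at each vertex the outgoing vectors $u_e$ and $u_j$ sum to zero.

The $u_j$ span $\mathbb Q^n$. Indeed, if $m$ is orthogonal to all of them, then $v\mapsto\langle m,h_v\rangle$ is harmonic on the connected graph $G$, and is therefore constant. So there are an integer $\nu\ge1$ and vectors $m_j\in\mathbb Z^n$ such that
$$\sum_j\langle m,u_j\rangle\,m_j=\nu m\qquad\text{for all }m\in\mathbb Z^n. \tag{1}$$

Let $W\subset\Lambda$ be a nonzero finite-dimensional $\mathbb Q$-subspace containing the $\ell_e$ and the coordinates of the $h_v$. The $\ell_e$ lie in the open half-space of $W\otimes_{\mathbb Q}\mathbb R$ on which the linear form induced by $W\subset\mathbb R$ is positive. Choose a rational simplicial cone, with generators in this half-space, that contains the $\ell_e$ in its interior. Scaling down its generators gives a basis $\lambda=(\lambda_1,\dots,\lambda_r)$ of $W$, consisting of positive reals, such that
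$$\ell_e=\alpha_e\cdot\lambda,\quad\alpha_e\in\mathbb Z_{>0}^r,\qquad\qquad \langle m,h_v\rangle=\beta_{m,v}\cdot\lambda,\quad\beta_{m,v}\in\mathbb Z^r .$$
The vector $\beta_{m,v}$ is linear in $m\in\mathbb Z^n$. For $e$ oriented from $v$ to $w$, linear independence of the $\lambda_i$ gives
$$\beta_{m,w}-\beta_{m,v}=\langle m,u_e\rangle\,\alpha_e. \tag{2}$$

### Step 2. A family independent of $N$

Let $S$ be the strict henselization of $\mathbb Z[t_1,\dots,t_r]$ at $(p,t_1,\dots,t_r)$. Choose a nodal curve $Y$ over $\overline{\mathbb F}_p$ with rational components and dual graph $G$. Choose distinct smooth points on $Y$, one on the component $a_j$ for each leg $j$. Add further marked points to make $Y$ stable.

The stack of stable pointed curves is smooth over $\mathbb Z$, and the smoothing parameters of the nodes form part of a system of étale coordinates [Kn]. By Hensel's lemma, $Y$ extends to a projective nodal curve $\mathcal Y$ over $S$, with sections $\sigma_j$ through the chosen points, such that the node $e$ has étale local equation
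$$\xi\eta=t^{\alpha_e}.$$
Here, for $e$ oriented from $v$ to $w$, the function $\xi$ restricts to a coordinate on the component $v$. The scheme $\mathcal Y$ is normal.

All entries of $\alpha_e$ are positive, so all nodes persist over $t_i=0$. Thus the divisor $t_i=0$ has one component $Y_{v,i}$ for each vertex $v$. Define
$$Z_m=\sum_{v,i}(\beta_{m,v})_i\,Y_{v,i}.$$
This divisor is Cartier. Along the smooth locus of the component $v$, its equation is $t^{\beta_{m,v}}$. At the node $e$, by (2), its equation is
$$t^{\beta_{m,v}}\xi^{\langle m,u_e\rangle}=t^{\beta_{m,w}}\eta^{-\langle m,u_e\rangle}. \tag{3}$$

By (3), the degree of $\mathcal O(Z_m)$ on the component $v$ of $Y$ is $\sum_e\langle m,u_e\rangle$, summed over the bounded edges leaving $v$. By balancing, the line bundle
$$P_m=\mathcal O\Big(Z_m+\sum_j\langle m,u_j\rangle\sigma_j\Big)$$
has degree zero on every component of $Y$. The assignment $m\mapsto P_m$ is a homomorphism.

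The line bundles of multidegree zero on $Y$ form the torsion group $(\overline{\mathbb F}_p^{\,*})^g$. Choose $\mu\ge1$ such that $P_m^\mu|_Y$ is trivial for all $m$. Then for every power $q$ of $p$,
$$P_m^{\mu q}\ \text{ is trivial modulo }\ (p,t_1^q,\dots,t_r^q). \tag{4}$$
To see this, lift a trivialization of $P_m^\mu|_Y$ locally to this nilpotent thickening. Two local lifts differ by a factor $1+f$ with $f\in(t_1,\dots,t_r)$. Since $(1+f)^q=1$ on the thickening, the $q$-th powers of the local lifts glue.

### Step 3. The map to the torus

Put $B=2\,|E(G)|\sum_e\ell_e$, and choose a power $q$ of $p$ with $q\min_i\lambda_i>B$. Choose a multiple $N_0$ of $\nu\mu q$ such that
$$N_0>2g\qquad\text{and}\qquad N_0\operatorname{val}(p)>B,$$
where $\operatorname{val}(p)=\infty$ if $\operatorname{char}K=p$. Let $N$ be a positive multiple of $N_0$.

Choose $\tau_i\in R$ with $\operatorname{val}\tau_i=\lambda_i/N$. The ring $R$ is strictly henselian, so $t_i\mapsto\tau_i$ extends to a local homomorphism $S\to R$. Let $\mathcal X=\mathcal Y\otimes_SR$, and keep the notation $\sigma_j,Z_m,P_m$ for the pullbacks. The generic fibre $X$ is smooth of genus $g$. The edge $e$ has length $\ell_e/N$, so $B(\mathcal X)=B/N$.

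By (4), each $P_m^{N/\nu}$ is trivial modulo an element $b\in R$ with
$$\operatorname{val}b=\min\Big(\operatorname{val}p,\ \frac qN\min_i\lambda_i\Big)>\frac BN .$$
Put
$$L_j=\mathcal O(N\sigma_j)\otimes P_{m_j}^{-N/\nu}.$$
Apply Lemmas 1 and 2, with $\operatorname{val}\delta=B/N$, to the canonical section of $\mathcal O(N\sigma_j)$. We obtain a section $s_j$ of $L_j$ whose divisor on the special fibre is $N\sigma_j$. Its divisor $D_j$ on $\mathcal X$ is therefore horizontal of degree $N$, and the points of $D_j$ on $X$ lie in the residue disc of $\sigma_j$.

By (1),
$$\bigotimes_jL_j^{\langle m,u_j\rangle}\cong\mathcal O\Big(N\sum_j\langle m,u_j\rangle\sigma_j\Big)\otimes P_m^{-N}\cong\mathcal O(-NZ_m).$$
Fix these isomorphisms on a basis of $\mathbb Z^n$ and extend multiplicatively. They turn $\prod_js_j^{\langle m,u_j\rangle}$ into a rational function $x^m$ on $\mathcal X$ with
$$\operatorname{div}(x^m)=NZ_m+\sum_j\langle m,u_j\rangle D_j. \tag{5}$$
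These functions define a morphism $x\colon X^\circ=X\setminus\bigcup_jD_j\to T$. It is finite, because the $D_j$ are disjoint and every $u_j$ is nonzero.

### Step 4. The tropicalization

We read off $\operatorname{trop}\circ x$ from (3) and (5), using $N\operatorname{val}(\tau^{\beta_{m,v}})=\langle m,h_v\rangle$.

- Points that reduce to the smooth locus of the component $v$, away from the $\sigma_j$, map to $h_v$.
- On the annulus of the node $e$, the map is $h_v+N\operatorname{val}(\xi)\,u_e$, with $0<\operatorname{val}\xi<\ell_e/N$. It covers the edge $e$ with slope $Nu_e$.
- On the residue disc of $\sigma_j$, the map is $h_{a_j}+\operatorname{val}(f_j)\,u_j$, where $f_j$ is the Weierstrass polynomial of $D_j$. This polynomial maps the open unit disc onto itself with degree $N$. So the disc covers leg $j$ with total weight $N$.

Thus the skeleton of $X^\circ$ pushes forward to exactly $N\Gamma$.

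### Step 5. Birationality

We may add to each $s_j$ any element of $\mathfrak mH^0(\mathcal X,L_j)$ without affecting Steps 3 and 4. The tuples obtained in this way are Zariski dense in $U=\prod_jH^0(X,L_j)$, so we may take $(s_j)$ general in $U$. Each $L_j|_X$ is very ample, since its degree is $N>2g$.

Fix distinct points $y,y'\in X$. Evaluation of all the $s_j$ at $y$ and $y'$ is a surjective linear map on $U$. The $u_j$ span $\mathbb Q^n$, so the condition $x(y)=x(y')$ has codimension $n\ge2$ among the tuples that vanish at neither point. The pairs $(y,y')$ form a surface. Hence, for a general tuple, $x$ identifies only finitely many pairs of distinct points.

A general $D_j$ is reduced on $X$, and $u_j$ is primitive. So some $x^m$ has a simple zero, and $x$ is separable onto its image. Therefore $x$ is birational onto the closed curve $C=x(X^\circ)$. This curve is irreducible of geometric genus $g$, and $\operatorname{Trop}(C)=N\Gamma$. ∎

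## 4. Proof of Theorem B

In the half-plane $\{(s,y):s\ge0\}$, consider the graph consisting of

- the segment from $(0,0)$ to $(1,0)$, with weight $2$;
- the sides of the triangle with vertices $(1,0),(2,1),(2,-1)$, with weight $1$;
- the rays from $(2,\pm1)$ in the directions $(1,\pm2)$, with weight $1$.

It is balanced except at the origin. Embed three copies in $\mathbb R^3$ by $(s,y)\mapsto sb_i+ye_2$, where $b_1=e_1$, $b_2=e_3$ and $b_3=-e_1-e_3$. Their union $\Gamma_0$ is a trivalent tropical curve with first Betti number $3$. Let $\Gamma_1,\Gamma_2,\Gamma_3$ be the corresponding components of $\Gamma_0\setminus\{0\}$. The third coordinate vanishes on $\Gamma_1$.

Suppose that $\operatorname{Trop}(C)=N\Gamma_0$, where $C$ is irreducible and its smooth projective model $X$ has genus at most $3$. Let $h\colon\Theta\to\Gamma_0$ be the map from a skeleton. Subdivide both graphs so that $h$ maps each edge onto an edge or a vertex. Put $\Theta_i=h^{-1}(\Gamma_i)$.

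At each point of $\Gamma_0$, no nonempty proper subset of the directions can be balanced. So a vertex of $\Theta$ that has one non-contracted edge has such an edge over every direction of $\Gamma_0$ at its image.

Consequently, in any connected component of $\Theta_i$ we can lift a path that runs to the triangle and then around it indefinitely. This gives a closed path over the triangle with nonzero winding number. Since $X$ has genus at most $3$, it follows that each $\Theta_i$ is connected, that all vertices of $\Theta$ have genus zero, and that three such closed paths generate $H_1(\Theta,\mathbb Q)$.

In particular, no edge joining $\Theta_i$ to $h^{-1}(0)$ lies on a cycle. If there were two such edges for the same $i$, they would lie on a cycle, either directly or by way of another $\Theta_{i'}$. So for each $i$ there is exactly one such edge $\epsilon_i$. Its slope is $2Nb_i$, and the three edges meet at one vertex $\theta$.

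Let $z$ be the third coordinate function. Choose a coordinate $\zeta$ on the rational component at $\theta$ so that $\epsilon_1,\epsilon_2,\epsilon_3$ correspond to $1,0,\infty$. The slopes show that the reduction of $z$ at $\theta$ is a constant times $\zeta^{2N}$. Rescale $z$ so that the constant is $1$.

Let $\Omega$ be the component of $X^{\mathrm{an}}\setminus\{\theta\}$ containing $\Theta_1$. It approaches $\theta$ only along $\epsilon_1$. The function $z$ has no poles on $\Omega$, because $\operatorname{val}z=0$ on $\Theta_1$. By the maximum principle, $z$ maps $\Omega$ into the open disc $|z-1|<1$. So $\Omega$ is a connected component of the preimage of this disc, and $z|_\Omega$ is finite over the disc. Its degree is the order of $\zeta^{2N}-1$ at $\zeta=1$.

If $2N\ne0$ in $\kappa$, this degree is $1$, and $\Omega$ is a disc. But $\Omega$ contains a cycle, which is a contradiction. ∎

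## 5. Proof of Theorem C

Apply Theorem A to the connected components of $\Gamma$, lifting straight lines directly. This gives a curve $C$ with $\operatorname{Trop}(C)=N\Gamma$. The following proposition completes the proof. It holds in every residue characteristic.

**Proposition 3.** *Let $C\subset T$ be a curve with $\operatorname{Trop}(C)\subset\Sigma$. There is a hypersurface $V\supset C$ whose tropicalization is a multiple of $\Sigma$. If $n\ge3$ and the Newton polytope of $\Sigma$ has dimension $n$, then $V$ can be taken integral.*

*Proof.* Write $\Sigma$ as the weighted corner locus of
$$\varphi(w)=\min_{m\in A}\big(\operatorname{val}c_m+\langle m,w\rangle\big),\qquad c_m\in K^*,$$
where each term is the unique minimum on a nonempty open region [MS]. Map $T$ to the projective space with coordinates $y_m$, $m\in A$, by $y_m=c_mx^m$. Let $\mathcal C$ be the closure over $R$ of the image of $C$.

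At each point of $C$, the minimum of the $\operatorname{val}y_m$ is attained at least twice. By continuity, the same holds at every $K$-point of $\mathcal C$. Every $\kappa$-point of the flat model $\mathcal C$ is the reduction of a $K$-point. So the special fibre of $\mathcal C$ contains none of the coordinate points.

Choose a form of some degree $k$ in the ideal of the special fibre that vanishes at no coordinate point. Lift it to a form over $R$ vanishing on $\mathcal C$. The coefficient of each $y_m^k$ is then a unit. Substituting $y_m=c_mx^m$ gives a Laurent polynomial $f$ vanishing on $C$.

On the region belonging to $m$, the term $y_m^k$ has strictly smaller valuation than every other term of the form. Hence the tropical polynomial of $f$ equals $k\varphi$ on each region, and so everywhere. This gives $\operatorname{Trop}(V(f))=k\Sigma$.

For the last assertion, consider the space of Laurent polynomials that vanish on $C$ and have support in $jk\operatorname{Conv}(A)$. For large $j$ it contains, up to a common monomial factor, the polynomials $F,x_1F,\dots,x_nF$ for every $F$ in a finite generating set of the ideal of $C$. The corresponding linear system has base locus $C$, of codimension at least $2$, and embeds $T\setminus C$. By Bertini's theorem, its general member is integral. Add to $f^j$ a general element of this space whose coefficients have large valuation. This does not change the tropical polynomial. ∎

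Since trees lift, Proposition 3 applies over the Puiseux series to Vigeland's lines. So the pairs shown not to lift in [BK, §7] do lift once the weights of the surface are scaled.

## 6. Proof of Theorem D

We use three results. Recall that a line bundle is *semiample* if some positive power is globally generated.

1. A nef line bundle on a projective scheme over a field of positive characteristic is semiample if it is semiample on its *exceptional locus*. This locus is the closure of the union of the positive-dimensional subvarieties on which the bundle is not big [Ke].
2. A numerically trivial line bundle on a projective scheme over $\overline{\mathbb F}_p$ is torsion [Ke].
3. A line bundle on a projective scheme over the ring of integers of a local field is semiample if it is semiample on both fibres. See [CT, Theorem 1.1] in equal characteristic and [Wi, Theorem 1.2] in mixed characteristic.

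We enlarge the local field whenever necessary.

### Step 1. The model

Put $\Sigma=\operatorname{Trop}(V)$. Choose a projective unimodular subdivision of $\mathbb R^3$ in which $\Gamma$ and the cells of $\Sigma$ are unions of cells. In case (b), require also that $\varphi$ be linear on its cells in $\Sigma$.

All initial degenerations of $V$ are smooth and irreducible. So the closure $\mathcal V$ of $V$ in the associated toric scheme is strictly semistable, with normal crossings boundary [HK]. Let $Y$ be its geometric special fibre. The vertices $v$, edges $e$ and $2$-cells of the subdivided $\Sigma$ correspond to smooth rational surfaces $Y_v$, curves $Y_e\cong\mathbb P^1$ and points of $Y$. We call these points *corners*. Put $\operatorname{wt}(e)=0$ if $e\not\subset\Gamma$.

The surface $Y_v$ compactifies $\operatorname{in}_vV$. This open surface has trivial Picard group, and its units are constants times monomials. So $\operatorname{Pic}(Y_v)$ is generated by the boundary curves $Y_e$, $e\ni v$, and the relations are the divisors of monomials.

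### Step 2. The line bundle

We claim that, after replacing $\Gamma$ by a multiple, there is a line bundle $L$ on $\mathcal V$ with
$$\deg L|_{Y_e}=\operatorname{wt}(e)\qquad\text{for all }e. \tag{6}$$

In case (b), take the toroidal divisor with support function $\varphi$. Its restriction to the generic fibre is the pullback of a positive power of $\mathcal O_{\mathbb P^3}(1)$.

In case (a), balancing says that the weights at $v$ define a linear form on $\operatorname{Pic}(Y_v)$. The intersection pairing on a smooth rational surface is unimodular, so this form is given by a line bundle on $Y_v$. These bundles are isomorphic along the double curves.

Let $\Delta$ be the complex of bounded cells of the subdivided $\Sigma$, which is the dual complex of $Y$. The obstruction to gluing the bundles at the triple points lies in $H^2(\Delta,\kappa^*)$. The obstructions to extending the glued bundle over $\mathcal V$ lie in $H^2(Y,\mathcal O)$. This group equals $H^2(\Delta,\kappa)$, because the structure sheaves of the strata have no higher cohomology.

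For $d\le3$ the Newton polytope has no interior lattice point. So every region of $\mathbb R^3\setminus\Sigma$ is unbounded, and $\mathbb R^3\setminus\Delta$ is connected. By Alexander duality both obstruction groups vanish. Grothendieck's existence theorem now gives $L$.

### Step 3. The restrictions to components

We show that each $L_v=L|_{Y_v}$ is of one of three kinds:

- trivial;
- nef and big;
- a *pencil*, meaning a positive rational multiple of $\chi^*\mathcal O(1)$ for a morphism $\chi\colon Y_v\to\mathbb P^1$ given by a monomial.

If $v\notin\Gamma$, then $L_v$ is trivial by (6). Assume from now on that $v\in\Gamma$.

If $v$ is an original vertex of $\Sigma$, then by hypothesis a multiple of $L_v$ is represented by an irreducible curve of positive self-intersection. So $L_v$ is nef and big.

If $v$ is interior to an original $2$-cell, then $Y_v$ is toric and $L_v$ is nef. Its polytope is a polygon or a segment, so $L_v$ is big or a pencil.

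Suppose that $v$ is interior to an original edge. Then $\operatorname{in}_vV\cong(\mathbb P^1\setminus\{0,1,\infty\})\times\mathbb G_m$, with coordinates $z,y$ and monomials $z^a(1-z)^by^c$. We use the same $z$ along the whole original edge. The star of $\Sigma$ at $v$ consists of three half-planes $\{(s,\eta):s\ge0\}$, glued along the *spine* $s=0$. Here $\eta$ is the valuation of $y$, and $s$ is the valuation of $z$, $1-z$ or $1/z$ respectively.

Represent $L_v$ by a boundary divisor with support function $\psi$, so that a monomial is a section exactly when its linear function is at least $\psi$. By (6), $\psi$ is concave on each half-plane. On the $i$-th half-plane we can therefore write
$$\psi(s,\eta)=\min_{c\in J}\big(a_i(c)\,s+c\,\eta\big).$$
Here $J$ is the compact interval determined by $\psi$ on the spine, and each $a_i$ is convex and piecewise linear.

The degrees of $L_v$ on the two spine curves are the values of $-(a_1+a_2+a_3)$ at the endpoints of $J$. These are nonnegative, so $a_1+a_2+a_3\le0$ on $J$ by convexity. The monomial sections of the powers of $L_v$ are the lattice points in the multiples of
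$$Q=\{(a,b,c):\ c\in J,\ \ a\ge a_1(c),\ \ b\ge a_2(c),\ \ -a-b\ge a_3(c)\}.$$
There are three cases.

- If $J$ is a point, then $\operatorname{Star}_v\Gamma$ is the spine, and $L_v$ is a pencil with $\chi=z$.
- If $J$ is not a point and $\sum a_i\equiv0$, then each $a_i$ is affine. So $\psi$ is the minimum of two linear functions, and $L_v$ is a pencil. Its degree on both spine curves is zero.
- Otherwise $Q$ has dimension $3$, so $L_v$ is big. It is nef, because a multiple is an effective boundary divisor and its degree on every boundary curve is nonnegative.

In particular, $L|_Y$ is nef.

### Step 4. The special fibre

The exceptional locus $E$ of $L|_Y$ consists of the trivial components, the pencil components, and the curves of degree zero in the big components. There are finitely many such curves, by the Hodge index theorem.

Choose an integer $M>0$ and, on each pencil component, a monomial $\chi_v$ with $\chi_v^*\mathcal O(1)=L_v^M$. Suppose that two pencil components $Y_v,Y_w$ meet along a curve $Y_e$ with $\operatorname{wt}(e)>0$. On $Y_e$, both $\chi_v$ and $\chi_w$ are constants times $\zeta^{\pm M\operatorname{wt}(e)}$. Here $\zeta=z$ if $e$ lies along a spine, and otherwise $\zeta$ is a toric coordinate on $Y_e$. The constants lie in $\overline{\mathbb F}_p^{\,*}$, so we can make them all $1$ by replacing $M$ by a multiple. Then the maps
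$$f_v=\chi_v+\chi_v^{-1}\colon Y_v\to\mathbb P^1$$
agree on all these curves $Y_e$.

Every other intersection of a pencil component $Y_v$ with another component of $E$ consists of points and curves of degree zero. So it has finite image under $f_v$. Choose a finite map $\phi\colon\mathbb P^1\to\mathbb P^1$ sending all these finitely many values to $\infty$.

Take $\phi\circ f_v$ on the pencil components, and the constant map $\infty$ on the other components of $E$. These maps agree on the reduced intersections. After composition with a power of Frobenius they agree on the scheme-theoretic intersections, and glue to a morphism $f\colon E\to\mathbb P^1$.

The bundle $f^*\mathcal O(1)$ is numerically equivalent to a positive power of $L|_E$. By result 2, $L|_E$ is semiample. By result 1, so is $L|_Y$.

### Step 5. The generic fibre and the lift

In case (b), $L$ is semiample on the generic fibre by Step 2.

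In case (a), the generic fibre of $\mathcal V$ is a blow-up of the smooth surface $\overline V\subset\mathbb P^3$. Its exceptional curves specialize to unions of curves $Y_e$, where $e$ is a ray whose direction is not one of the four standard directions. These rays have weight zero. So $L$ descends to $\overline V$, and it is nef there by specialization. A nef line bundle on a plane, a smooth quadric or a smooth cubic is semiample.

By result 3, some power $L^N$ is globally generated on $\mathcal V$. Choose a section that vanishes at no corner of $Y$, and let $C$ be its divisor on $V$.

A point of $C$ that tropicalized into the interior of a $2$-cell would specialize to the corresponding corner. So $\operatorname{Trop}(C)$ lies in the $1$-skeleton of the subdivided $\Sigma$. The weight of $\operatorname{Trop}(C)$ on an edge $e$ is the intersection number of the closure of $C$ with $Y_e$. By (6), this is $N\operatorname{wt}(e)$. Hence $\operatorname{Trop}(C)=N\Gamma$. ∎
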